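\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\rz}{\mathbb{R}}
\newcommand{\qz}{\mathbb{Q}}
\newcommand{\nz}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cun}{\mathcal{C}^\infty}
\newcommand{\can}{\mathcal{C}^\omega}
\newcommand{\oX}{\overline{X}}
\newcommand{\oB}{\overline{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Weyl laws on open manifolds with analytic ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

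\begin{abstract}
On an open manifold which is real-analytic up to infinity, a magnetic
Schr\"odinger operator with non-negative potential obeys a law
$N(\lambda)\approx C\lambda^a\log^b\lambda$ whenever its spectrum is discrete.
No ellipticity, homogeneity or non-degeneracy is required. This covers
polynomial fields on arbitrary semialgebraic domains, and all closed analytic
sub-Riemannian manifolds. A law of the same form holds for Dirac operators of
conformally Lie metrics on manifolds with corners, under an invertibility
condition at infinity.
\end{abstract}
\maketitle

\section{Introduction}

For an operator $H$ of Laplace type on a closed manifold of dimension $n$, the
counting function
$$N(\lambda):=\#\{\text{eigenvalues of $H$ smaller than }\lambda^2\}$$
satisfies $N(\lambda)\approx C\lambda^n$, where $\approx$ means that the
quotient tends to $1$. On an open manifold the spectrum can be discrete and yet
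grow faster. Moroianu \cite{mor} studied the Dirac operator of a metric
$x^{2p}g_0$, $p>0$, where $g_0$ is a cusp metric on the interior of a compact
manifold with boundary $\{x=0\}$. Under an invertibility condition at the
boundary he proved that
\begin{equation}\label{law}
N(\lambda)\approx C\lambda^a\log^b\lambda,\qquad C>0,
\end{equation}
with $(a,b)$ equal to $(n,0)$, $(n,1)$ or $(1/p,0)$ according as $p$ is larger
than, equal to or smaller than $1/n$. He also indicated, without proof, which
exponents to expect on manifolds with corners.

Laws of the form (\ref{law}) have been found one family at a time. They hold for
horn-shaped domains \cite{roz,sim}, for $x^2y^2$ and other degenerate homogeneous
potentials \cite{rob,sim,sol}, for certain magnetic bottles \cite{cdv}, and for
several classes of hypoelliptic operators \cite{met,mesj,cht}. Recent accounts
are in \cite{poti,ponge}, and a criterion for the classical phase-space formula
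is given in \cite{bdy}. In each case the proof uses a description of how the
operator degenerates. Without such a description, the methods of Fefferman and
Phong \cite{fef,feph} and of Mohamed and Nourrigat \cite{mono} give the order of
magnitude of $N(\lambda)$, but no asymptotics.

We show in this paper that analyticity alone implies (\ref{law}). Our data are
the following:
\begin{itemize}
\item a real-analytic manifold $M$ of dimension $n\geq1$ and a non-empty, open,
relatively compact subanalytic subset $X$;
\item analytic vector fields $Y_1,\ldots,Y_m$ on $M$ which, with their iterated
brackets, span $T_xM$ for every $x\in X$;
\item a function $q\in\can(M)$, positive on $X$, with $Y_jq\in q\,\can(M)$ for
all $j$;
\item a density $\mu=q^s\mu_0$, where $s\in\qz$ and $\mu_0$ is a positive
analytic density on $M$;
\item real functions $A_1,\ldots,A_m,V\in q^{-l}\can(M)$, $l\in\nz$, with
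$V\geq0$ on $X$.
\end{itemize}
The zero set of $q$ lies at infinite distance. For instance, $X$ may be the
interior of a manifold with boundary, $q$ a boundary-defining function, and the
$Y_j$ generators of the cusp vector fields. The basic operator is the one
defined in $L^2(X,\mu)$ by the closure of the form
\begin{equation}\label{schr}
Q(u)=\int_X\Big(\sum_{j=1}^m|(Y_j+iA_j)u|^2+V|u|^2\Big)d\mu,
\qquad u\in\cun_c(X).
\end{equation}

We allow systems as well. Let $\cE\to M$ be an analytic Hermitian bundle with an
analytic unitary connection $\nabla$. Set $Z_0:=1$ and
$Z_j:=\nabla_{Y_j}+iA_j$, and let $c_{jk}=c_{kj}^*$ be analytic endomorphisms of
$\cE$. For $u\in\cun_c(X,\cE)$ define
\begin{equation}\label{form}
Q(u)=\int_X\Big(\sum_{j,k=0}^m\langle c_{jk}Z_ju,Z_ku\rangle+V|u|^2\Big)d\mu.
\end{equation}
We assume that for some $c,C>0$,
\begin{equation}\label{coer}
Q(u)+C\|u\|^2\geq c\Big(\sum_{j=1}^m\|Z_ju\|^2+\int_XV|u|^2d\mu\Big).
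\end{equation}
For (\ref{schr}) this condition is automatic.

\begin{theorem}\label{th1}
Let $H$ be the self-adjoint operator defined by the closure of a form
(\ref{form}) satisfying (\ref{coer}). If the spectrum of $H$ is discrete, then
there exist $C>0$, a rational number $a\geq n$ and an integer $b\geq0$ such that
$$N(\lambda)\approx C\lambda^a\log^b\lambda.$$
\end{theorem}

Both the discreteness of the spectrum and the exponents $a,b$ can be read from
the volume of an explicit subanalytic set. The constant $C$ is a limit of
averages over local model operators. See Proposition \ref{growth}.

\begin{cor}\label{cor2}
Let $X\subset\rz^n$ be a non-empty open semialgebraic set, and let
$A_1,\ldots,A_n,V$ be real polynomials with $V$ bounded below on $X$. If the
operator $-\sum(\partial_j+iA_j)^2+V$ with Dirichlet condition has discrete
spectrum, then it obeys (\ref{law}) with $a\in\qz$, $b\in\nz$.
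\end{cor}

To our knowledge this is new already for $-\Delta+V$ on $\rz^n$, and for the
Dirichlet Laplacian of $X$. For $X=\rz^n$ and quasi-homogeneous fields,
Boyarchenko and Levendorskii \cite{bole} conjectured a law of this form, with a
constant given by the orbit method, and proved it in many cases. Corollary
\ref{cor2} establishes the form of the law without any homogeneity. We have not
compared the two expressions for the constant.

\begin{cor}\label{cor3}
On a closed analytic manifold with a positive analytic density, let
$Y_1,\ldots,Y_m$ be analytic vector fields satisfying H\"ormander's condition.
Then the sub-Laplacian $\sum Y_j^*Y_j$ obeys (\ref{law}) with $a\in\qz$,
$b\in\nz$.
\end{cor}

The equiregular case is due to M\'etivier \cite{met}. Colin de Verdi\`ere,
Hillairet and Tr\'elat \cite{cht} treated singular structures which are suitably
stratified and nilpotentizable. They anticipated a law of this form for all
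analytic structures; we know of no earlier proof. Some hypothesis of tameness is
needed in such statements: on singular Riemannian manifolds, $\lambda^n$ can be
corrected by any non-decreasing slowly varying factor \cite{cpr}.

The metrics $x^{2p}g_0$ collapse at infinity and are not covered by Theorem
\ref{th1}, but the same principle applies to them. Let $\oX$ be a compact
analytic manifold with corners, with interior $X$, whose boundary hypersurfaces
have analytic defining functions $x_1,\ldots,x_d$. Consider an analytic
\emph{Lie structure at infinity} \cite{aln}. This is an analytic vector bundle
$\cA$ with an analytic map $\cA\to T\oX$, bijective over $X$, whose sections form
a Lie algebra of vector fields tangent to the boundary. An analytic metric on
$\cA$ induces a complete metric $g_0$ on $X$. We call
\begin{equation}\label{conf}
g:=f^2g_0,\qquad f:=x_1^{p_1}\cdots x_d^{p_d},\qquad p_i\in\qz,\ p_i>0,
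\end{equation}
a \emph{conformally Lie metric}. Suppose that $X$ is spin, and let $N(\lambda)$
refer to the Friedrichs extension of $D_g^2$. When the Dirac operator $D_g$ is
essentially self-adjoint, $N(\lambda)$ counts its eigenvalues in
$(-\lambda,\lambda)$.

\begin{theorem}\label{th4}
Assume that for some $c>0$, all compactly supported spinors which vanish on a
certain compact subset of $X$ satisfy
\begin{equation}\label{inv}
\|D_g\phi\|_{L^2(g)}\geq c\,\|\phi/f\|_{L^2(g)}.
\end{equation}
Then the spectrum is discrete and, for some $C>0$,
$$N(\lambda)\approx C\lambda^n\Vol(\{f\geq1/\lambda\},g).$$
In particular (\ref{law}) holds with $a\in\qz$, $b\in\nz$.
\end{theorem}

For cusp metrics, (\ref{inv}) holds as soon as $D_{g_0}$ is Fredholm, and we
obtain the growth rates for corners predicted in \cite{mor} (Example
\ref{corners}). Note that for a smooth boundary, \cite{mor} needs neither
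analyticity nor the rationality of $p$, and gives $C$ in closed form.

We do not classify the degenerations of $H$. We localize $H$ to a ball of radius
$r$ around a point $x$ and rescale. The resulting operators either have no low
eigenvalue, or belong to a compact family. Their eigenvalues are transcendental
functions of $(x,r)$, but they depend continuously on the coefficients. By the
Stone--Weierstrass theorem they are therefore \emph{uniform limits} of
subanalytic functions. Integrals of subanalytic functions have asymptotics of
the form (\ref{law}), and the existence of the leading term survives uniform
limits.

Several ingredients come from elsewhere. The rescaling is that of Nagel, Stein
and Wainger \cite{nsw}, in the uniform version of Street \cite{street}. Compact
families of limit operators are central in the work of Helffer and Nourrigat
\cite{heno} and in \cite{amy}. Averaging model operators against a limit of
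algebraic measures was proposed in \cite{bole}. The localization of Riesz means
follows \cite{sosp,frge}.

\section{Review of subanalytic functions}

Embed $M$ as a closed analytic submanifold of a Euclidean space. From now on
\emph{subanalytic} means globally subanalytic \cite{drmi}. This class contains
the semialgebraic sets, the relatively compact subanalytic subsets of $M$, and
the graphs of analytic maps restricted to such subsets. It is stable under
Boolean operations and projections. Hence compositions, inverses, rational
powers and derivatives of subanalytic maps are subanalytic. A \emph{subanalytic
family} is the family of fibers of one subanalytic set. We use three facts.

\begin{itemize}
\item[(S1)] \cite{drmi} In a subanalytic family of functions of one variable, the
number of intervals of monotonicity is bounded. The boundary of a subanalytic
subset of $\rz^n$ has dimension at most $n-1$, and it is a $\mathcal C^2$
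hypersurface outside a subanalytic set of dimension at most $n-2$. A bounded
subanalytic set of dimension at most $k$ has finite $k$-dimensional Hausdorff
measure.
\item[(S2)] \cite{dries,lisp} A Hausdorff limit of compact sets of dimension at
most $k$, taken from one bounded subanalytic family, is subanalytic of dimension
at most $k$.
\item[(S3)] \cite{clr} If the $k$-dimensional volumes in a subanalytic family of
sets of dimension at most $k$ are finite, they are given by a polynomial in
subanalytic functions of the parameter and their logarithms.
\end{itemize}

Let $(S_r)_{0<r\leq r_0}$ be a subanalytic family of subsets of $M$ and $\nu_r$ a
subanalytic family of non-negative densities with $\nu_r(S_r)<\infty$. We apply
(S3) to the regions under the graphs of these densities and use Puiseux
expansions. It follows that either $\nu_r(S_r)=0$ for small $r$, or
\begin{equation}\label{vol}
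\nu_r(S_r)\approx c\,\omega(1/r)\quad\text{as }r\to0,\qquad
\omega(\lambda):=\lambda^a\log^b\lambda,
\end{equation}
for some $c>0$, $a\in\qz$, $b\in\nz$.

\begin{defi}
A function on a subanalytic set is \emph{tame} if it is a uniform limit of
bounded subanalytic functions.
\end{defi}

Tame functions form a uniformly closed algebra. They are stable under
composition on the right with subanalytic maps, and under extension by zero from
subanalytic subsets.

\begin{lemma}\label{tame}
Let $\Omega$ be a subanalytic set and $B\subset\rz^n$ a ball.
\begin{enumerate}
\item Let $\theta_w:\oB\to\rz^k$, $w\in\Omega$, be uniformly bounded and
uniformly Lipschitz, and let $\cK$ be their closure in the uniform norm. Assume
that $w\mapsto\theta_w(z)$ is tame for each $z$. Then $w\mapsto G(\theta_w)$ is
tame for every continuous function $G$ on $\cK$.
\item If $F$ is tame on $\Omega\times B$, then $\int_BF(w,z)dz$ is tame on
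$\Omega$.
\item Let $\omega$ be a function as in (\ref{vol}) and suppose that
$\nu_r(S_r)=O(\omega(1/r))$. Then for every tame $F$, the quotient
$\omega(1/r)^{-1}\int_{S_r}F(x,r)\,d\nu_r(x)$ has a finite limit as $r\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The space $\cK$ is compact and the evaluations at points separate its
elements. Apply the Stone--Weierstrass theorem.

(2) Extend $F$ by zero to a cube and integrate one variable at a time. By uniform
approximation we may assume at each step that $F$ is subanalytic. By (S1) its
variation in the chosen variable is uniformly bounded. So its Riemann sums,
which are subanalytic, converge uniformly.

(3) For $F\geq0$ bounded and subanalytic, apply (\ref{vol}) to $F\nu_r$. The
quotient is bounded, and it either vanishes for small $r$ or is equivalent to
some $c\,r^{a'}|\log r|^{b'}$. Hence it converges. The general case follows,
since the quotient is linear in $F$ and is $O(\sup|F|)$.
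\end{proof}

\section{The analytic structure at small scales}

In Sections 3--5 we work with the data of Theorem \ref{th1}. Adding a constant
to $H$ does not affect (\ref{law}), so we assume that (\ref{coer}) holds with
$C=0$. Fix a compact subanalytic neighborhood $K$ of $\oX$ in $M$.

For a word $I=(j_1,\ldots,j_k)$ in $\{1,\ldots,m\}$, of length $|I|=k\geq1$, let
$Y_I+iA_I$ be the iterated commutator of the scalar operators $Y_j+iA_j$. Set
also $V_I:=Y_{j_1}\cdots Y_{j_k}V$ and $V_\emptyset:=V$.

\begin{lemma}\label{noeth}
There exist $\kappa\geq1$ and smooth real functions $c_{IJ}^L,c_I^L$ near $K$
such that
\begin{align}
[Y_I+iA_I,Y_J+iA_J]&=\sum_{|L|\leq\min(\kappa,|I|+|J|)}c_{IJ}^L(Y_L+iA_L),
&&|I|,|J|\leq\kappa,\label{str}\\
V_I&=\sum_{|L|\leq\kappa}c_I^LV_L,&&|I|=\kappa+1,\label{strv}
\end{align}
and such that the $Y_I$ with $|I|\leq\kappa$ span $TX$.
\end{lemma}
\begin{proof}
Since $Y_jq/q$ is analytic, the pairs $(Y_I,q^lA_I)$ and the functions $q^lV_I$
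are analytic. Near each point they all extend holomorphically to one complex
neighborhood. The words of length at most $k$ generate there two increasing
sequences of coherent subsheaves of free sheaves of finite rank. Such sequences
are locally stationary \cite[Ch.~5, \S6]{grre}. By compactness, there is a
$\kappa$ such that the words of length at most $\kappa$ generate everything near
each point of $K$. Taking real parts and using a partition of unity, we get
(\ref{strv}), and also (\ref{str}) when $|I|+|J|>\kappa$. For
$|I|+|J|\leq\kappa$, (\ref{str}) follows from the Jacobi identity.
\end{proof}

From now on all words have length at most $\kappa$. Let $X'\supset X$ be the set
of interior points of $K$ where $q>0$ and the $Y_I$ span the tangent space. For
$0<r\leq r_0$, with $r_0$ small, put $W_I:=r^{|I|}Y_I$. Given $x\in X'$, let
$(I_1,\ldots,I_n)$ be the first tuple, in some fixed order, which maximizes
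$|W_{I_1}\wedge\cdots\wedge W_{I_n}|$ at $x$. Let $\nu_r$ be the density on $X'$
which takes the value $1$ on this tuple at each $x$. Define
$$\Phi_{x,r}(z):=\exp(z_1W_{I_1}+\cdots+z_nW_{I_n})\,x,\qquad |z|\leq1.$$
Flows of analytic vector fields are analytic, so $\Phi$ is subanalytic in
$(x,r,z)$. The family $\nu_r$ is subanalytic as well.

Below, all constants are independent of $(x,r)$. A family of functions is
\emph{bounded in $\cun$} if each derivative is uniformly bounded. Vector fields
\emph{span uniformly} if at each point one of their maximal minors is bounded
away from zero by a fixed constant.

\begin{lemma}[\cite{nsw}, {\cite[Theorem 4.1]{street}}]\label{chart}
There is a ball $B=\{|z|<\eta\}$ on which every $\Phi_{x,r}$ is a diffeomorphism
onto its image. The fields $\Phi_{x,r}^*W_I$ are bounded in $\cun(B)$, and the
matrix of $\Phi_{x,r}^*W_{I_1},\ldots,\Phi_{x,r}^*W_{I_n}$ is within $1/2$ of the
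identity.
\end{lemma}

The cited theorem applies to any finite system of vector fields whose brackets
are linear combinations of the same fields. Its constants depend only on upper
bounds for the derivatives of the fields and of the coefficients, and not on a
lower bound for the determinant. By (\ref{str}), our coefficients
$r^{|I|+|J|-|L|}c_{IJ}^L$ satisfy such bounds.

We write $W_I$ also for the pull-back to $B$. Smooth functions on $M$ pull back
to families bounded in $\cun(B)$. This applies to $W_Iq/q$ and to the divergence
of $W_I$ with respect to $\mu$. Therefore $q>0$ on the chart, and
$$\Phi_{x,r}^*\mu=\Lambda(x,r)\,h(z)\,dz,\qquad h(0)=1,$$
with $\log h$ bounded in $\cun(B)$.

We next construct a continuous partition of unity. Fix a small
$\eta_1<\eta/2$, and set
$$B_1:=\{|z|<\eta_1\},\qquad \psi(z):=(\eta_1-|z|)_+,\qquad
\psi_{x,r}:=\psi\circ\Phi_{x,r}^{-1},$$
the last function being extended by zero. Let $\Omega$ be the subanalytic set of
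those $(x,r)$ for which $\Phi_{x,r}(B_1)$ meets $X$, and let $\Omega_r$ be its
fibers.

\begin{lemma}\label{part}
There exist functions $\chi_{x,r}$, $(x,r)\in\Omega$, with
$c\,\psi_{x,r}\leq\chi_{x,r}\leq C\psi_{x,r}$, such that on $X$
\begin{equation}\label{unity}
\int_{\Omega_r}\chi_{x,r}^2\,d\nu_r(x)=1,\qquad
\int_{\Omega_r}|rY_j\chi_{x,r}|^2\,d\nu_r(x)\leq C\quad\text{a.e.}
\end{equation}
The functions $\chi_{x,r}\circ\Phi_{x,r}$ are uniformly Lipschitz, and tame in
$(x,r)$ for each $z$.
\end{lemma}
\begin{proof}
Let $y$ lie in a chart which meets $X$. For $r_0$ small, the chart centered at
$y$ is contained in $X'$. The $W_I$ are bounded in every chart. Following a flow
line backwards, we see that if $y=\Phi_{x,r}(z)$ with $|z|$ small, then
$x=\Phi_{y,r}(z')$ with $|z'|\leq C|z|$. The same holds with $x$ and $y$
exchanged. Thus, for $\eta_1$ small, the function $x\mapsto\psi_{x,r}(y)$ is
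supported in $\Phi_{y,r}(B)$, and it is at least $\eta_1/2$ on the image of a
fixed smaller ball. By Lemma \ref{chart}, $\Phi_{y,r}^*\nu_r$ is comparable to
$dz$. Hence
$$\sigma(y,r):=\int_{X'}\psi_{x,r}(y)^2\,d\nu_r(x)$$
lies between two positive constants, and it is tame by Lemma \ref{tame}(2).
Since $|W_I\psi_{x,r}|\leq C$, we also have $|W_I\sigma|\leq C$. Take
$\chi_{x,r}:=\sigma(\cdot,r)^{-1/2}\psi_{x,r}$.
\end{proof}

The rescaled potentials need not be bounded, but their size on the whole chart
is governed by two numbers. Put $\hat V_I:=r^{|I|+2}\,V_I\circ\Phi_{x,r}$ and
$\hat V:=\hat V_\emptyset$.

\begin{lemma}\label{gauge}
There exist subanalytic functions $\Psi_1,\Psi_2\geq0$ on $\Omega$, and real
functions $\varphi=\varphi_{x,r}\in\cun(B)$, with the following properties. Set
$\alpha_I:=r^{|I|}A_I\circ\Phi_{x,r}-W_I\varphi$.
\begin{enumerate}
\item We have $\alpha_I=O(\Psi_1)$ and $\hat V_I=O(\Psi_2)$ in $\cun(B)$, and
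$\sum_I|\hat V_I|\geq c\,\Psi_2$ on $B$.
\item Where $\Psi_1\neq0$, the fields $W_I+\Psi_1^{-1}\alpha_I\partial_t$ span
uniformly on $B\times\rz$.
\item For fixed $z$ and $R$, $\alpha_I(z)$ is tame on $\{\Psi_1\leq R\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, combinations have coefficients bounded in $\cun(B)$. By
(\ref{strv}), each $W_j\hat V_I$ is a combination of the $\hat V_L$. By iteration
so is each $W_J\hat V_I$, and hence each partial derivative of $\hat V_I$. Set
$\Psi_2:=\sum|\hat V_I(0)|$. The assertions on $\hat V_I$ follow from Gronwall's
inequality along rays.

Let $P_I:=W_I+ir^{|I|}A_I\circ\Phi_{x,r}$, and write $W_I=\sum_ke_I^kW_{I_k}$.
Then
$$P_I-\sum_ke_I^kP_{I_k}=:i\beta_I$$
is a multiplication operator. If a combination $\sum\gamma_LP_L$ has order zero,
then $\sum_L\gamma_Le_L^k=0$ for all $k$, so it equals $i\sum\gamma_L\beta_L$. By
(\ref{str}), this applies to $[P_{I_k},i\beta_I]=iW_{I_k}\beta_I$. Thus the
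derivatives of $\beta_I$ are combinations of the $\beta_L$. With
$\Psi_1:=\sum|\beta_I(0)|$ we get, as before, $\beta_I=O(\Psi_1)$ in $\cun(B)$
and $\sum|\beta_I|\geq c\,\Psi_1$.

Define a $1$-form $\vartheta$ by $P_{I_k}=W_{I_k}+i\vartheta(W_{I_k})$, so that
$P_I=W_I+i\vartheta(W_I)+i\beta_I$ for all $I$. Inserting this in (\ref{str})
shows that $d\vartheta(W_{I_j},W_{I_k})$ is a combination of the $\beta_L$. Hence
$d\vartheta$ and its primitive
$$\vartheta'_z:=\int_0^1t\,(d\vartheta)_{tz}(z,\cdot)\,dt$$
are $O(\Psi_1)$ in $\cun(B)$. Choose $\varphi$ with
$d\varphi=\vartheta-\vartheta'$. Then $\alpha_I=\beta_I+\vartheta'(W_I)$, which
proves (1). Each $\Psi_1^{-1}\beta_I\partial_t$ is a combination of the fields in
(2), which proves (2). Finally, $\beta_I$ and $d\vartheta$ are subanalytic in
$(x,r,z)$, so (3) follows from Lemma \ref{tame}(2).
\end{proof}

\section{Local models}

\subsection{The model of a chart}
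Cover $K$ by finitely many analytic unitary frames of $\cE$. For $r_0$ small we
can select, subanalytically in $x$, one which is defined on the whole chart. To
a section $u$ supported in $X\cap\Phi_{x,r}(B_1)$ we associate the vector-valued
function $v=e^{i\varphi}\,u\circ\Phi_{x,r}$. It is supported in
$$\cO:=B_1\cap\Phi_{x,r}^{-1}(X).$$
With $\|v\|^2:=\int|v|^2h\,dz$, we have $\|u\|^2=\Lambda\|v\|^2$ and
$r^2Q(u)=\Lambda\,Q_\theta(v)$, where
\begin{equation}\label{qt}
Q_\theta(v):=\int\Big(\sum_{j,k=0}^m\langle\hat c_{jk}\hat Z_jv,\hat Z_kv\rangle
+\hat V|v|^2\Big)h\,dz.
\end{equation}
Here $\hat Z_0=1$ and $\hat Z_j=W_j+i\alpha_j$. The matrices $\hat c_{jk}$ absorb
the connection form of $\nabla$. They are subanalytic and bounded in $\cun(B)$.
By (\ref{coer}), for $v\in\cun_c(\cO)$ we have $Q_\theta(v)\geq0$ and
\begin{equation}\label{lcoer}
\sum_j\|\hat Z_jv\|^2+\int|\hat V||v|^2h\,dz\leq C\big(Q_\theta(v)+\|v\|^2\big).
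\end{equation}

Let $\Gamma:=\oB_1\setminus\cO$ and $\delta(z):=\dist(z,\Gamma)$. Write $\chi$
for $\chi_{x,r}\circ\Phi_{x,r}$. The \emph{model} at $(x,r)$ is the following
list of functions on $\oB_1$:
$$\theta(x,r):=(W_j,\alpha_j,\hat V,\hat c_{jk},h,\chi,\delta).$$
For $R\geq1$ we define the \emph{allowed region}
\begin{equation}\label{allowed}
\Omega^R:=\Big\{(x,r)\in\Omega;\ \Psi_1+\Psi_2\leq R,\
\max_{\oB_1}\delta\geq1/R\Big\}.
\end{equation}
This set is subanalytic. Over it, the models satisfy the hypotheses of Lemma
\ref{tame}(1). Let $\cK^R$ be their closure. Every $\theta\in\cK^R$ still
determines an open set $\cO=\{\delta>0\}\subset B_1$ and a form (\ref{qt}).

\begin{defi}
For $E>0$, the \emph{local Riesz mean} of $\theta$ is
$$G_E(\theta):=\sup\sum_k\big(E\|v_k\|^2-Q_\theta(v_k)\big).$$
The supremum is over all finite (possibly empty) families $v_k\in\cun_c(\cO)$
such that the Gram matrix of the $v_k/\chi$ is at most the identity.
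\end{defi}

It suffices to use families for which the $v_k/\chi$ are orthonormal. Indeed, a
unitary change of the family makes them orthogonal and preserves the sum. We can
then discard the non-positive terms and normalize the others. We write
$G_E(x,r)$ for $G_E(\theta(x,r))$.

We shall use the subelliptic estimate
\begin{equation}\label{sub}
\|v\|_{H^\epsilon}\leq C\Big(\|v\|+\sum_{j=1}^m\|W_jv\|\Big)
\end{equation}
for Lipschitz functions supported in a fixed compact set. Kohn's proof
\cite{kohn} gives the same $\epsilon>0$ and $C$ for any family of systems of
vector fields which is bounded in $\cun$, and whose brackets of length at most
$\kappa$ span uniformly.

\subsection{Stability of the Dirichlet condition}
For arbitrary domains the Dirichlet condition can be lost in a Hausdorff limit.
This does not happen in a subanalytic family. The next lemma is an analogue of
\v Sver\'ak's theorem \cite{sverak} on plane domains with boundedly many holes.

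\begin{lemma}\label{dir}
Consider a sequence in $\Omega$ along which $W_{j,i}\to W_j$ locally in
$\cun(B)$ and $\Gamma_i\to\Gamma$ in the Hausdorff sense. Let
$v_i\in\cun_c(\cO_i)$ converge to $v$ in $L^2$, with $W_{j,i}v_i$ bounded in
$L^2$. Then $v$ lies in the closure of $\cun_c(B_1\setminus\Gamma)$ for the norm
$\|v\|+\sum\|W_jv\|$. If $v/\psi\in L^2(B_1)$, the same holds after adding
$\|v/\psi\|$ to the norm.
\end{lemma}
\begin{proof}
The distribution $W_jv$ is in $L^2(B)$, being the weak limit of $W_{j,i}v_i$. By
(S2), the set $\Gamma$ and the graphs of the $W_j$ over $\oB_1$ are subanalytic.
Call a point of $\partial\Gamma$ regular if $\partial\Gamma$ is a $\mathcal C^2$
hypersurface near it, transversal to some $W_j$. The other points of
$\partial\Gamma$ form a compact subanalytic set $\Sigma$. The $W_j$ satisfy
H\"ormander's condition, so they cannot all be tangent to an open piece of
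hypersurface. By (S1), $\dim\Sigma\leq n-2$.

Let $\delta=\dist(\cdot,\Gamma)$. We claim that for every compact set
$L\subset\oB_1\setminus\Sigma$,
\begin{equation}\label{strip}
\int_{L\cap\{\delta<\tau\}}|v|^2dz=O(\tau^2)\qquad\text{as }\tau\to0.
\end{equation}
Let $U$ be the open set of points at distance less than $\tau$ from both $L$ and
$\Gamma$. By transversality there is a constant $C_L$ such that, for small
$\tau$, every point of $U$ has the form $\exp(tW_j)y$ with $y\in\Gamma$ and
$|t|\leq C_L\tau$. Set
$$T_i:=\bigcup_{j}\ \bigcup_{|t|\leq C_L\tau}\exp(tW_{j,i})\,\Gamma_i.$$
Every point of $U$ is then a limit of points of $T_i$. The flow of $W_{j,i}$ is
conjugate by the chart to that of $r_iY_j$, so the $T_i$ belong to one
subanalytic family. By (S2), a subsequence of $\partial T_i$ converges to a
compact set of measure zero. A point of $U$ outside this set is the center of a
ball which, for large $i$, meets $T_i$ and avoids $\partial T_i$. This ball lies
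in $T_i$. So along the subsequence, the characteristic function of $T_i$ tends
to $1$ almost everywhere on $U$.

On the other hand, $v_i$ vanishes on $\Gamma_i$, and the flows have bounded
Jacobians. Integration along flow lines gives
$$\int_{T_i}|v_i|^2dz\leq C(C_L\tau)^2\sum_j\|W_{j,i}v_i\|^2.$$
This proves (\ref{strip}). In particular $v=0$ almost everywhere on $\Gamma$.

We now approximate $v$. By truncating its real components we may assume that it
is bounded. The set $\Sigma$ has finite $(n-2)$-dimensional measure, hence zero
$H^1$ capacity. So there are Lipschitz functions $0\leq\zeta\leq1$, vanishing
near $\Sigma$, which tend to $1$ in $H^1(B)$. Since $v$ is bounded,
$\zeta v\to v$. We may thus assume that the support of $v$ avoids $\Sigma$. These
operations decrease $|v|$, so they preserve (\ref{strip}). By dominated
convergence they are also compatible with the weight $1/\psi$.

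The functions $\min\{1,(\delta/\tau-1)_+\}\,v$ have compact support in
$B_1\setminus\Gamma$, so they lie in the required closure by Friedrichs' lemma on
mollifiers. By (\ref{strip}) they remain bounded as $\tau\to0$, so they converge
weakly to $v$. A closed subspace is weakly closed, and the lemma follows.
\end{proof}

\subsection{The local Riesz means}

\begin{prop}\label{proper}
\begin{enumerate}
\item For every $E$ there exists $R$ such that $G_E=0$ on
$\Omega\setminus\Omega^R$.
\item For every $R$ there exist $E,c>0$ such that $G_E\geq c$ on $\Omega^R$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) If $G_E(x,r)>0$, there is a $v\in\cun_c(\cO)$ with $\|v\|=1$ and
$Q_\theta(v)<E$. The left-hand side of (\ref{lcoer}) is then bounded in terms of
$E$.

Suppose $\Psi_1\geq1$. The brackets of the fields
$W_j+\Psi_1^{-1}\alpha_j\partial_t$ are the fields of Lemma \ref{gauge}(2). Apply
(\ref{sub}) on $B\times\rz$ to this system and to the function
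$v(z)e^{i\Psi_1t}\zeta(t)$, for a fixed non-zero $\zeta\in\cun_c(\rz)$. We get
$$\Psi_1^\epsilon\leq C\Big(1+\sum_j\|\hat Z_jv\|\Big).$$
So $\Psi_1$ is bounded. Hence so are $\alpha_j$, $\|W_jv\|$ and, by (\ref{sub}),
$\|v\|_{H^\epsilon}$.

Now take any sequence in $\{G_E>0\}$, with corresponding functions $v_i$. After
passing to a subsequence, the hypotheses of Lemma \ref{dir} hold with a limit
$v\neq0$. Therefore $\Gamma\neq\oB_1$, and $\max\delta_i$ does not tend to $0$.

Suppose that $\Psi_2\to\infty$ along this sequence. By Lemma \ref{gauge}(1) we
may assume that $\hat V/\Psi_2$ converges locally in $\cun$ to a function $F$.
The $\hat V_I$ are derivatives of $\hat V$ along the $W_j$, so the lower bound in
that lemma shows that $F$ has no zero of infinite order. Thus $F\neq0$ almost
everywhere. But (\ref{lcoer}) gives $\int|F||v|^2dz=0$, a contradiction.

(2) The set $\cO$ contains a ball of radius $1/R$. On the concentric ball of
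half the radius we have $\chi\geq c/R$. A standard bump function $v$ in this
ball, normalized by $\|v/\chi\|=1$, satisfies $\|v\|\geq c/R$ and
$Q_\theta(v)\leq C_R\|v\|^2$. Take $E=C_R+1$.
\end{proof}

\begin{prop}\label{cont}
The function $G_E$ is continuous on $\cK^R$. Consequently $G_E(x,r)$ is tame on
$\Omega$.
\end{prop}
\begin{proof}
It is enough to show that $G_E(\theta_i)\to G_E(\theta)<\infty$ whenever
$\theta_i=\theta(x_i,r_i)$, with $(x_i,r_i)\in\Omega^R$, converges to
$\theta\in\cK^R$.

A family admissible for $\theta$ is supported in $\cO_i$ for large $i$. It
becomes admissible for $\theta_i$ after multiplication by a factor tending to
$1$. Hence $G_E(\theta)\leq\liminf G_E(\theta_i)$.

Conversely, consider a family $(v_{k,i})_k$ for $\theta_i$ with the
$v_{k,i}/\chi_i$ orthonormal. We diagonalize the form
$E\|\cdot\|^2-Q_{\theta_i}$ on its span and discard the non-positive directions.
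On the remaining space, (\ref{lcoer}) and (\ref{sub}) give
$\|v\|_{H^\epsilon}\leq C\|v\|$. By Rellich's lemma its dimension is bounded
independently of $i$. Since $\|v_{k,i}\|\leq\sup\chi_i$, the numbers
$G_E(\theta_i)$ are bounded.

Choose such families with sums within $1/i$ of $G_E(\theta_i)$. Pass to a
subsequence realizing $\limsup G_E(\theta_i)$, along which they have a fixed
number of elements and each $v_{k,i}$ converges as in Lemma \ref{dir} to some
$v_k$. By Fatou's lemma, the Gram matrix of the $v_k/\chi$ is at most the
identity. For $w\in\cun_c(\cO)$ and large $i$ we have
$Q_{\theta_i}(v_{k,i}-w)\geq0$. Expanding and using weak convergence, we get
$$\liminf Q_{\theta_i}(v_{k,i})\geq
2\operatorname{Re}Q_\theta(v_k,w)-Q_\theta(w).$$
By Lemma \ref{dir} we can let $w$ tend to $v_k$, and the right-hand side then
tends to $Q_\theta(v_k)$. Therefore
$$\limsup G_E(\theta_i)\leq\sum_k\big(E\|v_k\|^2-Q_\theta(v_k)\big)
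\leq G_E(\theta).$$
The last inequality uses the weighted assertion of Lemma \ref{dir}, since $\chi$
is comparable to $\psi$.

By Lemma \ref{tame}(1), $G_E$ is tame on every $\Omega^R$. By Proposition
\ref{proper} it vanishes outside one of these sets.
\end{proof}

\section{Riesz means and eigenvalue growth}

Set
$$\rho(\lambda):=\Tr(1-H/\lambda^2)_+\in[0,\infty],\qquad
J_E(r):=\int_{\Omega_r}G_E(x,r)\,d\nu_r(x).$$
The spectrum of $H$ is discrete if and only if $\rho(\lambda)$ is finite for all
$\lambda$.

\begin{lemma}\label{sand}
There is a constant $C_0$, independent of $E$ and $r$, such that
$$J_E(r)\leq E\rho(\sqrt E/r)\leq J_{E+C_0}(r).$$
\end{lemma}
\begin{proof}
The middle term is the trace of $T:=(E-r^2H)_+$. For an orthonormal family $u_k$
with $\chi_{x,r}u_k\in\cun_c(X,\cE)$,
$$\sum_k\big(E\|\chi_{x,r}u_k\|^2-r^2Q(\chi_{x,r}u_k)\big)
\leq\Tr(\chi_{x,r}T\chi_{x,r}).$$
So the right-hand side bounds $G_E(x,r)$. By (\ref{unity}), its integral is
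$\Tr T$. This proves the first inequality.

For $u\in\cun_c(X,\cE)$ and $j\geq1$ we have
$Z_j(\chi_{x,r}u)=\chi_{x,r}Z_ju+(Y_j\chi_{x,r})u$. Differentiating
(\ref{unity}) gives $\int\chi_{x,r}Y_j\chi_{x,r}\,d\nu_r(x)=0$. Thus the mixed
terms in $Q(\chi_{x,r}u)$ integrate to zero, and
$$\int r^2Q(\chi_{x,r}u)\,d\nu_r(x)\leq r^2Q(u)+C_0\|u\|^2.$$
For a finite orthonormal family $u_k\in\cun_c(X,\cE)$ we deduce
$$\sum_k\big(E-r^2Q(u_k)\big)\leq\int\sum_k\big((E+C_0)\|\chi_{x,r}u_k\|^2
-r^2Q(\chi_{x,r}u_k)\big)d\nu_r(x).$$
The restrictions of the $u_k$ to a chart have Gram matrix at most the identity.
Approximating $\chi_{x,r}u_k$ by mollifications of $(\chi_{x,r}-\tau)_+u_k$, with
$\tau\to0$, we see that the integrand is at most $G_{E+C_0}(x,r)$. The supremum
of the left-hand side is $\Tr T$.
\end{proof}

Let $\Omega^R_r$ denote the fibers of the allowed region (\ref{allowed}).

\begin{prop}\label{growth}
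Let $R$ be sufficiently large. The spectrum of $H$ is discrete if and only if
$\nu_r(\Omega_r^R)<\infty$ for all small $r$. In that case
$\nu_r(\Omega_r^R)\approx c_R\,\omega(1/r)$, with $c_R>0$ and with
$\omega(\lambda)=\lambda^a\log^b\lambda$ independent of $R$. Moreover,
\begin{equation}\label{const}
\lim_{\lambda\to\infty}\frac{\rho(\lambda)}{\omega(\lambda)}
=\lim_{E\to\infty}E^{-1-a/2}\lim_{r\to0}\frac{J_E(r)}{\omega(1/r)}.
\end{equation}
All the limits exist, and the common value is finite and positive.
\end{prop}
\begin{proof}
Take $R$ so large that the bounded function $G_{1+C_0}$ vanishes outside
$\Omega^R$. Lemma \ref{sand} and Proposition \ref{proper}(2) give a constant
$C_R$ with
$$C_R^{-1}\rho(1/r)\leq\nu_r(\Omega^R_r)\leq C_R\,\rho(C_R/r).$$
This proves the criterion. If the spectrum is discrete, the middle term is
finite and positive for small $r$, so (\ref{vol}) applies to it. Since
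$\omega(t\lambda)\approx t^a\omega(\lambda)$ for each $t>0$, the numbers
$$\rho_-:=\liminf\frac{\rho(\lambda)}{\omega(\lambda)},\qquad
\rho_+:=\limsup\frac{\rho(\lambda)}{\omega(\lambda)}$$
are finite and positive. In particular $\omega$ does not depend on $R$.

For each $E$, the function $G_E$ is tame and vanishes outside some $\Omega^R$. By
Lemma \ref{tame}(3), $J_E(r)/\omega(1/r)$ has a limit $j_E$. Lemma \ref{sand} now
yields
$$E^{1+a/2}\rho_+\leq j_{E+C_0}\leq(E+C_0)^{1+a/2}\rho_-.$$
Letting $E\to\infty$ we obtain $\rho_+=\rho_-$ and (\ref{const}).
\end{proof}

\section{The Dirac operator of a conformally Lie metric}

We turn to the setting of Theorem \ref{th4}. Where $f$ is comparable to
$1/\lambda$, a wavelength has $g_0$-size comparable to $1$, so single charts no
longer suffice. We replace localization by polynomial approximation.

Extend the analytic data to a neighborhood $M$ of $\oX$. Take finitely many
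analytic sections spanning $\cA$ near $\oX$. After correcting them by a positive
endomorphism of $\cA$, we get fields $Y_j$ such that $\sum Y_j\otimes Y_j$ is
the metric dual to $g_0$. Their brackets are combinations of the $Y_j$, so Lemma
\ref{chart} applies with $\kappa=1$. The functions $Y_jx_i/x_i$ are analytic, so
the charts stay in $X$.

The spin structure extends to $\cA$. By Koszul's formula, $D_0:=D_{g_0}$ is a
polynomial of degree one in the $Y_j$, with analytic coefficients in any analytic
frame. We write Schwartz kernels as matrices, using a piecewise analytic unitary
frame defined on a finite subanalytic partition of $\oX$.

By conformal covariance, $D_g$ is unitarily equivalent to $f^{-1/2}D_0f^{-1/2}$
in $L^2(g_0)$, as in \cite[Section 3]{mor}. Put
$$D_f:=f^{-1/2}D_0f^{1/2}=D_0+\tfrac12c(df/f),\qquad L:=D_f^*D_f,$$
where $c(\cdot)$ is Clifford multiplication. Our operator $H$ is then the
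Friedrichs extension of $f^{-1}Lf^{-1}$. Condition (\ref{inv}) says that
$\|D_fu\|\geq c\|u\|$ for $u$ supported near infinity. With a cut-off function we
deduce that $L+f^2$ is bounded below by a positive constant.

For $\lambda\geq1$ define
$$w:=1+\lambda f,\qquad\xi:=\lambda f/w,\qquad L_\lambda:=w^{-1}Lw^{-1}.$$
Then $L+\lambda^2f^2\geq c\,w^2$, so that, uniformly in $\lambda$,
\begin{equation}\label{gap}
L_\lambda+\xi^2\geq c\,(L_\lambda+1),\qquad c>0.
\end{equation}
Moreover,
$$T_\lambda:=(1+H/\lambda^2)^{-1}=\lambda^2f(L+\lambda^2f^2)^{-1}f
=\xi(L_\lambda+\xi^2)^{-1}\xi.$$
We transport these operators unitarily to the $L^2$ space of the complete metric
$g_\lambda:=w^2g_0$, and take kernels with respect to its volume. A family of
kernels is called tame if it is a tame function of $(x,y,\lambda)$.

\begin{lemma}\label{approx}
For every $\epsilon>0$ there exist $\tau>0$ and self-adjoint operators
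$S_\lambda$ such that $\|S_\lambda-T_\lambda\|\leq\epsilon$ for all
$\lambda\geq1$, and such that every power $S_\lambda^k$, $k\geq1$, has a tame
kernel supported in $\{\xi\geq\tau\}\times\{\xi\geq\tau\}$.
\end{lemma}
\begin{proof}
Use at $x$ the chart $\Phi_{x,r}$ with $r=r_0/w(x)$. The functions $f/f(x)$ and
$w/w(x)$ and their inverses are bounded in $\cun(B)$. So in these charts
$g_\lambda$ is uniformly equivalent to the Euclidean metric, and $L_\lambda$ is
an operator of Laplace type for $g_\lambda$ whose coefficients are subanalytic and
bounded in $\cun(B)$.

Let $F$ be a real even Schwartz function whose Fourier transform is supported in
a sufficiently small fixed interval. By finite propagation speed, the kernel of
$F(\sqrt{L_\lambda})$ at $(x,y)$ vanishes unless $y=\Phi_{x,r}(z)$ with
$|z|<\eta/4$. It depends only on the coefficients on $\{|z|\leq\eta/2\}$. It is
a continuous function of $z$ and of these coefficients in the $\cun$ topology,
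as one sees by transplanting the operator to a torus and using elliptic
regularity. On a set bounded in $\cun$, this topology agrees with the uniform
one. By Lemma \ref{tame}(1), the kernel is tame.

Composing a tame kernel on the left with such an operator amounts to an
integration over the chart at $x$. By Lemma \ref{tame}(2), the result is tame.
Consider finite products of operators $F(\sqrt{L_\lambda})$ and of
multiplications by bounded subanalytic functions of $(x,\lambda)$, with at least
one factor of the first kind. By induction, they all have tame kernels.

Let $P_\lambda:=(L_\lambda+1)^{-1}$. By the Stone--Weierstrass theorem in
$\mathcal C_0[0,\infty)$, it is a norm limit, uniformly in $\lambda$, of real
polynomials without constant term in operators $F(\sqrt{L_\lambda})$. By
(\ref{gap}) we have $0\leq P_\lambda^{1/2}(1-\xi^2)P_\lambda^{1/2}\leq1-c$. Hence
the series
$$T_\lambda=\sum_{k\geq0}\xi P_\lambda\big((1-\xi^2)P_\lambda\big)^k\xi$$
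converges in norm, uniformly in $\lambda$. To obtain $S_\lambda$, truncate the
series, replace $P_\lambda$ by a polynomial approximation, and replace the two
outer factors $\xi$ by $\xi\cdot1_{\{\xi\geq\tau\}}$ with $\tau$ small.
\end{proof}

\section{Proofs of the main results}

\noindent{\bf Proof of Theorem \ref{th1}.}
Let $\rho_\infty>0$ be the limit (\ref{const}). Then
$$\int_0^{\lambda^2}N(\sqrt t)\,dt=\lambda^2\rho(\lambda)
\approx\rho_\infty\lambda^{a+2}\log^b\lambda.$$
On sections supported in a small ball of $X$, the form $Q$ is bounded by a
multiple of the squared $H^1$ norm. So $N(\lambda)\geq c\lambda^n$ for large
$\lambda$, and $a\geq n$. Since $N$ is non-decreasing, the monotone density
theorem allows us to differentiate the asymptotics. This gives
$N(\lambda)\approx(1+\tfrac a2)\rho_\infty\lambda^a\log^b\lambda$.
\qed

\medskip
\noindent{\bf Proof of Corollaries \ref{cor2} and \ref{cor3}.}
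For Corollary \ref{cor2}, add a constant so that $V\geq0$ on $X$. Take
$M=S^n=\rz^n\cup\{\infty\}$ and $q=(1+|x|^2)^{-1}$. The functions $q$ and $x_jq$
and the fields $Y_j=\partial_j$ are analytic on $S^n$, and $Y_jq=-2(x_jq)q$.
Polynomials of degree at most $l$ belong to $q^{-l}\can(S^n)$. Lebesgue measure
is a constant multiple of $q^{-n}$ times the round density, and semialgebraic
sets are subanalytic in $S^n$. So Theorem \ref{th1} applies.

For Corollary \ref{cor3}, take $X=M$ and $q=1$. The spectrum is discrete by
(\ref{sub}).
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{th4}.}
The set $\{\lambda f\geq1\}$ is compact, so (\ref{vol}) gives
$$v(\lambda):=\lambda^n\Vol(\{f\geq1/\lambda\},g)
=\int_{\{\lambda f\geq1\}}(\lambda f)^ndg_0\approx c\,\omega(\lambda)$$
for some $\omega(\lambda)=\lambda^a\log^b\lambda$. Take a maximal family of
disjoint $g_\lambda$-balls of a fixed small radius, centered in this set. There
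are at least $c\,v(\lambda)$ of them. Each carries a bump spinor $u$ with
$$\langle Lu,u\rangle\leq C\|wu\|^2\leq C'\lambda^2\|fu\|^2$$
in $L^2(g_0)$. By the min-max principle,
$\liminf N(\lambda)/\omega(\lambda)>0$.

Let $S_\lambda$ be as in Lemma \ref{approx}. It is a Hilbert--Schmidt operator.
Since $\epsilon$ is arbitrary, $T_\lambda$ is compact and the spectrum of $H$ is
discrete. On $\{\xi\geq\tau\}$ we have $1\leq w\leq\lambda f/\tau$, so the
$g_\lambda$-volume of this set is at most $v(\lambda/\tau)=O(\omega(\lambda))$.
By Lemma \ref{tame}(3), $\Tr(S_\lambda^k)/\omega(\lambda)$ converges for every
$k\geq2$.

Write $\mathcal N(t,S)$ for the number of eigenvalues of $S$ larger than $t$. The
$S_\lambda$ are uniformly bounded, so the convergence of these moments implies
that $\mathcal N(t,S_\lambda)/\omega(\lambda)$ has a finite limit for all but
countably many $t>0$. Given $0<t_1<t_2<1$, choose $\epsilon<(t_2-t_1)/2$ and such
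a $t$ in $(t_1+\epsilon,t_2-\epsilon)$. Then
$$\mathcal N(t_2,T_\lambda)\leq\mathcal N(t,S_\lambda)
\leq\mathcal N(t_1,T_\lambda).$$
Since $\mathcal N(t,T_\lambda)=N(\lambda\sqrt{1/t-1})$, it follows that
$N/\omega$ is bounded for large $\lambda$, and that
$$(1/t_2-1)^{a/2}\limsup\frac{N(\lambda)}{\omega(\lambda)}
\leq(1/t_1-1)^{a/2}\liminf\frac{N(\lambda)}{\omega(\lambda)}.$$
Let $t_1$ and $t_2$ tend to $1/2$.
\qed

\begin{example}\label{corners}
Let $g_0$ be an analytic cusp metric on a manifold with corners. Near a corner,
$\cA$ is spanned by the fields $x_i^2\partial_{x_i}$ and by the coordinate fields
along the corner. Assume that $D_0$ is Fredholm, so that $\|D_0u\|\geq c\|u\|$
for $u$ supported near infinity. The function
$\tilde f:=\prod\min(x_i,\epsilon)^{p_i}$ satisfies
$|d\log\tilde f|_{g_0}\leq C\epsilon$. For small $\epsilon$ and such $u$ we get
$$\|\tilde f^{-1/2}D_0u\|\geq\tfrac c2\|\tilde f^{-1/2}u\|.$$
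Since $\tilde f$ is comparable to $f$, condition (\ref{inv}) follows.

Near a corner, the density $f^ndg_0$ is comparable to $\prod x_i^{np_i-2}$ times
a smooth positive density. Let $p:=\min p_i$, and let $k$ be the largest number
of hypersurfaces with $p_i=p$ which have a common point. Integrating in the
variables $-p_i\log x_i$, we deduce from Theorem \ref{th4} that
$$N(\lambda)\approx\begin{cases}
C\lambda^n&\text{for }p>1/n,\\
C\lambda^n\log^k\lambda&\text{for }p=1/n,\\
C\lambda^{1/p}\log^{k-1}\lambda&\text{for }p<1/n.
\end{cases}$$
\end{example}

For the Schr\"odinger form (\ref{schr}), discreteness is our only spectral
hypothesis. For Dirac operators we needed (\ref{coer}) or (\ref{inv}), which
prevent a strong field or a collapsing end from carrying states of low energy.
We do not know whether they can be removed.

\medskip
\noindent{\bf Problem.} Let $D$ be a self-adjoint Dirac operator on $\rz^n$ with
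a matrix-valued polynomial potential. If the spectrum of $D$ is discrete, does it
obey a law of the form (\ref{law})?

\end{document}
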